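\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=black]{hyperref}

\newcommand\bR{\mathbb R}
\newcommand\coh{\mathrm{Coh}}
\newcommand\eps{\varepsilon}
\newcommand\dd{\,\mathrm{d}}
\newcommand\step[1]{\medskip\noindent{\bf #1}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title{Rigidity for distance-regular metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the compact connected metric measure spaces whose coherent algebra is as small as possible: those in which the measure of the intersection of two balls is determined by the radii and the distance between the centers. They are the compact rank-one symmetric spaces. As an application we classify the infinite Delsarte spaces.

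In other words, Wang's theorem on compact two-point homogeneous spaces survives the removal of the group from its hypothesis. Nothing is assumed about smoothness, dimension or curvature; the manifold structure is extracted from the coherent algebra.
\end{abstract}

\section*{Introduction}

Higman's coherent algebras \cite{hig} are spaces of square matrices that are stable under transposition and form unital algebras for both the matrix product and the entrywise product. Every finite graph generates one. For a connected graph it contains all functions of the path distance, and the graphs for which it contains nothing else are the following (see \cite{bcn}).

\begin{definition}
A finite connected graph is {\it distance-regular} if the number of vertices $z$ with $d(x,z)=i$ and $d(y,z)=j$ depends only on $i$, $j$ and $d(x,y)$.
\end{definition}

The condition holds whenever the automorphism group is transitive on the pairs at each distance. The converse fails badly: there are distance-regular graphs of arbitrarily large diameter that are not even vertex-transitive \cite{dk}.

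Chirvasitu \cite{chi} extended coherent algebras to compact metric measure spaces $(X,d,\mu)$. Convolution replaces the matrix product, and the resulting algebra $\coh(X)$ acts on $L^2(X)$ by integral operators. It serves as a substitute for the algebra of intertwiners of a symmetry group, computable from $d$ and $\mu$ alone. He showed that it is generically as large as possible, which rules out classical and quantum symmetry.

We apply the same tool at the other end of the scale, where $\coh(X)$ consists of functions of $d$. By Lemma \ref{le.dr} this amounts to

\begin{definition}\label{def.dr}
A compact metric measure space is {\it distance-regular} if, for closed balls, $\mu(B(x,s)\cap B(y,t))$ depends only on $s$, $t$ and $d(x,y)$.
\end{definition}

For connected spaces the outcome is the opposite of what graphs suggest:
\begin{equation*}
\text{On a compact connected space, distance-regularity forces two-point homogeneity.}
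\end{equation*}
The precise statement is as follows (see Theorem \ref{th.main}).

\begin{theorem}\label{th.main-init}
A connected distance-regular compact metric measure space with more than one point is a sphere, a real, complex or quaternionic projective space, or the Cayley plane. Its measure is the normalized volume, and its metric is a strictly increasing function of the standard Riemannian distance.
\end{theorem}

This settles a classification problem from the theory of codes and designs. Neumaier \cite{neu} introduced {\it Delsarte spaces} as a common setting for $Q$-polynomial association schemes, spheres and projective spaces. Godsil \cite{god} and Levenshtein \cite{lev} developed design theory and universal bounds for codes in essentially this generality. Finite examples abound, but the only known infinite ones are the spaces just listed. By Wang's theorem \cite{wang} there is no other compact connected example with a two-point transitive isometry group. The axioms supply no group, however, and to our knowledge it has remained open whether other infinite examples exist. They do not (see Theorem \ref{th.del}).

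\begin{theorem}
The infinite compact Delsarte spaces are exactly the compact rank-one symmetric spaces, with their normalized volumes and with multiples of their chordal metrics.
\end{theorem}

Besides Wang's theorem, the closest earlier result is Szab\'o's solution of the Lichnerowicz conjecture for compact simply connected harmonic manifolds \cite{sza}. Among complete simply connected Riemannian manifolds, the condition in Definition \ref{def.dr} characterizes the harmonic ones \cite{sza,ch}. We use Szab\'o's theorem in the last step of the proof. What is new is the passage from an arbitrary metric measure space to a harmonic manifold. Smoothness has been obtained from eigenfunction maps by Huang \cite{hua}, under a synthetic lower Ricci bound; we assume no such bound. A general framework for continuous association schemes is developed in \cite{voit}.

The smoothness part of the argument needs much less than distance-regularity. It gives a group-free version of the structure theory of homogeneous spaces of compact groups \cite{mz} (see Theorem \ref{th.smooth} and Corollary \ref{cor.mz}).

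\begin{theorem}
Suppose that every member of $\coh(X)$ is constant on the diagonal. Then $X$ is an inverse limit of closed real-analytic manifolds along fiber bundle projections. If $X$ is also finite-dimensional and locally connected, it is a manifold.
\end{theorem}

Section \ref{se.prel} gathers background on coherent algebras, semialgebraic sets and harmonic manifolds.

In Section \ref{se.eig} we map $X$ to Euclidean spaces by eigenfunctions and prove that the images are manifolds. Their algebraicity comes from an argument of Kirchheim and Preiss \cite{kp}. The new point is that the coherent algebra forces the tangent space to depend {\it polynomially} on the point, which leaves no room for singularities.

Section \ref{se.dr} contains the classification of distance-regular spaces, a description of the disconnected ones, and the application to Delsarte spaces.

\section{Preliminaries}\label{se.prel}

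\subsection{Coherent algebras}

A {\it metric measure space} $(X,d,\mu)$ is a compact metric space with a Borel probability measure of full support. All functions are real-valued. A {\it kernel} is an element of $C(X\times X)$. Kernels are multiplied pointwise and by convolution, and they act on $L^2(X)$:
\begin{equation*}
(F*G)(x,z)=\int F(x,y)G(y,z)\dd\mu(y),\qquad (T_Ff)(x)=\int F(x,y)f(y)\dd\mu(y).
\end{equation*}
We say that $F$ has {\it finite rank} if $T_F$ does. Equivalently, the functions $F(x,\cdot)$ span a finite-dimensional space.

A function on $X\times X$ is {\it radial} if it depends only on $d(x,y)$. Since $d$ is a quotient map onto its range, a radial kernel has the form $f\circ d$ with $f$ continuous.

The following is the real form of \cite[Definition 3.1]{chi}.

\begin{definition}
The {\it coherent algebra} $\coh(X)$ is the smallest closed unital subalgebra of $C(X\times X)$, for the pointwise product, that contains $d$ and is stable under convolution and under exchange of the two variables. We call it {\it homogeneous} if each of its members is constant on the diagonal.
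\end{definition}

By Weierstrass approximation, $\coh(X)$ contains $\phi(F_1,\dots,F_n)$ whenever it contains the $F_i$ and $\phi$ is continuous. The {\it law} of a map defined on $X$ is the push-forward of $\mu$. For a continuous map the support of the law is the range, because $\mu$ has full support.

\begin{lemma}\label{le.law}
Suppose $\coh(X)$ is homogeneous and let $F_1,\dots,F_n\in\coh(X)$. The law and the range of $y\mapsto(F_1(x,y),\dots,F_n(x,y))$ do not depend on $x$.
\end{lemma}
\begin{proof}
The integral of a continuous function $\phi$ against this law is the value at $(x,x)$ of $\phi(F_1,\dots,F_n)*1\in\coh(X)$.
\end{proof}

\begin{lemma}\label{le.dr}
The following conditions are equivalent:
\begin{enumerate}
\item[(a)] $X$ is distance-regular;
\item[(b)] the law of $z\mapsto(d(x,z),d(y,z))$ depends only on $d(x,y)$;
\item[(c)] every member of $\coh(X)$ is radial.
\end{enumerate}
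When they hold, $\coh(X)$ is homogeneous and chains can be transported: if $d(x,y)=d(x',y')$, then for any points $x=z_0,z_1,\dots,z_m=y$ there are points $x'=z_0',z'_1,\dots,z_m'=y'$ with
\begin{equation}\label{eq:chain}
d(z'_{i-1},z'_i)=d(z_{i-1},z_i),\qquad 1\le i\le m.
\end{equation}
\end{lemma}
\begin{proof}
The measures in Definition \ref{def.dr} form the distribution function of the law in (b), so (a) and (b) are equivalent. Both (b) and (c) say that $(f\circ d)*(g\circ d)$ is radial for all continuous $f$ and $g$. Radial kernels are constant on the diagonal.

Passing to supports in (b), we find $z_1'$ with $d(x',z_1')=d(x,z_1)$ and $d(y',z_1')=d(y,z_1)$. Now repeat with the pairs $(z_1,y)$ and $(z_1',y')$, and so on.
\end{proof}

\subsection{Semialgebraic sets}

We need two facts from \cite[\S\S2.8, 2.9]{bcr}. First, a semialgebraic set $Y\subseteq\bR^N$ is a finite disjoint union of semialgebraic real-analytic submanifolds, its {\it strata}, the largest of whose dimensions is $\dim Y$. Second, $\dim(\overline S\setminus S)<\dim S$ for every nonempty semialgebraic set $S$.

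Write $Y^\circ$ for the set of points near which $Y$ is a real-analytic submanifold, of whatever dimension.

\begin{lemma}\label{le.strata}
$Y^\circ$ is dense in $Y$, and it contains points where the local dimension is $\dim Y$.
\end{lemma}
\begin{proof}
Let $U$ be a nonempty open subset of $Y$, and let $S$ have the largest dimension among the strata meeting $U$. The closure of any other stratum meets $S\cap U$ in a set of dimension less than $\dim S$. So some point of $S\cap U$ avoids all these closures, and $Y$ coincides with $S$ near it. For the last claim take $U=Y$.
\end{proof}

\subsection{Harmonic manifolds}\label{subse.harm}

We write $r$ for Riemannian distance. A Riemannian manifold is {\it harmonic} if, on a punctured neighborhood of each point $x$, the Laplacian of $r(x,\cdot)$ is a function of $r(x,\cdot)$; see \cite[Chapter 6]{besse} for equivalent definitions. The condition is local, so it passes to coverings.

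The {\it compact rank-one symmetric spaces} are the round spheres (including the circle), the real, complex and quaternionic projective spaces, and the Cayley plane, with multiples of their standard metrics. Their isometry groups are transitive on the pairs at each distance.

\begin{theorem}[Szab\'o \cite{sza}]\label{th.sza}
A compact simply connected harmonic manifold of dimension at least two is a compact rank-one symmetric space.
\end{theorem}

Consider a compact rank-one symmetric space of diameter $\ell$ with its normalized volume. Let $Z_0,Z_1,\dots$ be the kernels of the projections onto its successive Laplace eigenspaces, so that $Z_i*Z_j=\delta_{ij}Z_j$. It is classical that $Z_j$ is a polynomial of degree exactly $j$ in $\cos(\pi r/\ell)$, namely a multiple of a Jacobi polynomial \cite{gan}. In particular this polynomial has $j$ distinct zeros in $(-1,1)$. The {\it chordal metric} is $\sin(\pi r/2\ell)$.

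\section{Eigenspaces}\label{se.eig}

The operator $T_d$ is compact and self-adjoint. Enumerate its distinct nonzero eigenvalues, and let $V_j\subseteq C(X)$ be the sum of the eigenspaces for the first $j$ of them. If there are only finitely many, the sequence $V_j$ is taken to be eventually constant. Choose nested orthonormal bases of the $V_j$ and use them as the coordinates of maps
\begin{equation*}
e_j:X\to\bR^{N_j},\qquad N_j=\dim V_j.
\end{equation*}
Set
\begin{equation*}
Y_j=e_j(X),\qquad \nu_j=(e_j)_*\mu,\qquad K_j(x,y)=\langle e_j(x),e_j(y)\rangle.
\end{equation*}
The measure $\nu_j$ has support $Y_j$, and forgetting coordinates gives surjections $Y_{j+1}\to Y_j$. Maps of this kind are a standard tool for harmonic manifolds \cite[Chapter 6]{besse}.

\begin{lemma}\label{le.eig}
Each $K_j$ belongs to $\coh(X)$, and the maps $e_j$ identify $X$ with $\varprojlim Y_j$. If some $e_j$ is locally injective, then $e_j$ is injective for all large $j$.
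\end{lemma}
\begin{proof}
Define $g$ on the spectrum of $T_d$ to be $\lambda^{-2}$ at the first $j$ nonzero eigenvalues and $0$ elsewhere. This function is continuous, so it is a uniform limit of polynomials $p_n$. The kernel of $T_d\,p_n(T_d)\,T_d$ is a linear combination of convolution powers of $d$, and its value at $(x,y)$ is
\begin{equation*}
\langle p_n(T_d)\,d(\cdot,y),\ d(x,\cdot)\rangle_{L^2}.
\end{equation*}
These kernels therefore converge uniformly to the kernel of $T_d\,g(T_d)\,T_d$. That operator is the projection onto $V_j$, whose kernel is $K_j$.

Suppose $e_j(x)=e_j(y)$ for all $j$. Then $T_df(x)=T_df(y)$ for every eigenfunction $f$ of $T_d$, including those with eigenvalue $0$. Hence $d(x,\cdot)-d(y,\cdot)$ is orthogonal to all of $L^2(X)$. Being continuous it vanishes, and $x=y$. By compactness, $X\to\varprojlim Y_j$ is a homeomorphism.

Finally, a locally injective $e_j$ separates all pairs with $0<d(x,y)<\eta$, for some $\eta>0$. The remaining off-diagonal pairs form a compact set, so they are all separated by a single $e_{j'}$.
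\end{proof}

For the rest of this section $\coh(X)$ is homogeneous. The next lemma is the analogue of the fact that, in a transitive permutation representation, each irreducible constituent has multiplicity at most its degree.

\begin{lemma}\label{le.mult}
Let $G\in\coh(X)$ have finite rank. Then $\coh(X)*G$ is finite-dimensional, and so is the span of the functions $T_Ff$, for $F\in\coh(X)$ and $f$ in the range of $T_G$.
\end{lemma}
\begin{proof}
Fix $x_0\in X$. By Lemma \ref{le.law}, the linear map $H\mapsto H(x_0,\cdot)$ is injective on $\coh(X)$. It sends $\coh(X)*G$ into the finite-dimensional span of the functions $G(y,\cdot)$, which proves the first claim.

Choose a basis $H_1,\dots,H_m$ of $\coh(X)*G$. Each $H_i$ has finite rank. The function $T_Ff$ lies in the range of $T_{F*G}$, hence in the sum of the ranges of the $T_{H_i}$.
\end{proof}

We come to the main result of the section.

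\begin{theorem}\label{th.smooth}
If $\coh(X)$ is homogeneous, then each $Y_j$ is a closed real-analytic submanifold of $\bR^{N_j}$, with all components of the same dimension, and $\nu_j$ is its normalized volume. The maps $Y_{j+1}\to Y_j$ are fiber bundle projections.
\end{theorem}
\begin{proof}
We omit the index $j$ until the last step. By homogeneity $K(x,x)$ is constant, so
\begin{equation}\label{eq:chord}
|e(x)-e(y)|^2=K(x,x)+K(y,y)-2K(x,y)
\end{equation}
defines a member of $\coh(X)$. By Lemma \ref{le.law}, the distribution of $b\mapsto|a-b|$ under $\nu$ is the same for all $a\in Y$. The first two steps are the arguments of \cite{kp} and \cite{chr} for measures with this property.

\step{(1): $Y$ is algebraic.} The polynomial $p_i(a)=\int|a-b|^{2i}\dd\nu(b)$ takes a constant value $c_i$ on $Y$. Suppose $a\in\bR^N$ satisfies $p_i(a)=c_i$ for all $i$. Compactly supported measures on $\bR$ are determined by their moments, so $b\mapsto|a-b|^2$ has the same distribution as it does for a point of $Y$. That distribution has $0$ in its support, whence $a\in Y$. Thus $Y$ is the common zero set of the polynomials $p_i-c_i$.

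\step{(2): On $Y^\circ$, the measure $\nu$ is a constant multiple of volume.} Put
\begin{equation*}
w_\eps(a,b)=\max(0,1-|a-b|/\eps).
\end{equation*}
The integral $m(\eps)=\int w_\eps(a,b)\dd\nu(b)$ does not depend on $a\in Y$. Let $U$ be a nonempty open subset of $Y$ that is a $k$-dimensional submanifold, and let $\sigma$ be its volume measure. For $f\in C_c(U)$, as $\eps\to0$,
\begin{equation*}
\eps^{-k}\int f(a)w_\eps(a,b)\dd\sigma(a)\longrightarrow\kappa_kf(b)
\end{equation*}
uniformly in $b\in Y$, where $\kappa_k>0$ depends only on $k$. Integration against $\nu$ gives
\begin{equation*}
\eps^{-k}m(\eps)\int f\dd\sigma\longrightarrow\kappa_k\int f\dd\nu.
\end{equation*}
Taking $f$ nonnegative and nonzero shows that $\eps^{-k}m(\eps)$ has a finite positive limit, say $\kappa_kc$. It follows that $\nu=c\sigma$ on $U$.

The function $m$ determines $k$ and $c$, so these do not depend on $U$. By Lemma \ref{le.strata}, $k=\dim Y$. If $k=0$ then $Y$ is finite, so in the next two steps we assume $k\ge1$.

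\step{(3): The tangent projection is polynomial.} Let $W\subseteq C(Y)$ be the span of the functions
\begin{equation}\label{eq:W}
a\mapsto\int\phi(|a-b|^2)f(b)\dd\nu(b),
\end{equation}
where $\phi$ is continuous and $f$ is a polynomial of degree at most $2$. The pull-back of \eqref{eq:W} to $X$ is $T_F(f\circ e)$, where $F(x,y)=\phi(|e(x)-e(y)|^2)$ belongs to $\coh(X)$.

Consider $G=(1+K)^2\in\coh(X)$, the square being pointwise. It is a linear combination, with positive coefficients, of the kernels $u(e(x))u(e(y))$, where $u$ runs over the monomials of degree at most $2$. So $G$ has finite rank and the range of $T_G$ contains every $f\circ e$. By Lemma \ref{le.mult}, $W$ is finite-dimensional.

When $\phi$ is a polynomial, so is \eqref{eq:W}. Such functions span a uniformly dense subspace of $W$, which by finite-dimensionality is all of $W$. Hence $W$ consists of restrictions of polynomials.

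Now consider the matrix-valued functions
\begin{equation*}
A_\eps(a)=\eps^{-k-2}\int w_\eps(a,b)\,(b-a)(b-a)^{\mathsf T}\dd\nu(b),\qquad a\in Y.
\end{equation*}
Their entries lie in the span $W'$ of the products of elements of $W$ with polynomials of degree at most $2$. This is a finite-dimensional space of polynomial functions on $Y$, and it does not depend on $\eps$. For $a\in Y^\circ$, step (2) gives
\begin{equation*}
\lim_{\eps\to0}A_\eps(a)=c\int_{T_aY}\max(0,1-|v|)\,vv^{\mathsf T}\dd v=c'\cdot(\text{orthogonal projection onto }T_aY),
\end{equation*}
with $c'>0$ independent of $a$. Since $Y^\circ$ is dense, the evaluations at its points span the dual of $W'$. So the entries of $A_\eps$ converge in $W'$.

We conclude that there is a polynomial map $P:\bR^N\to M_N(\bR)$ whose value at each $a\in Y^\circ$ is the orthogonal projection onto $T_aY$. By continuity, $P(a)$ is an orthogonal projection of rank $k$ for {\it every} $a\in Y$.

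\step{(4): $Y^\circ=Y$.} For $v\in\bR^N$ consider the polynomial vector field $\xi_v(a)=P(a)v$. If a polynomial $f$ vanishes on $Y$, then its derivative $\xi_vf$ vanishes on $Y^\circ$, and hence on $Y$. The same then holds for all $\xi_v^if$. Integral curves of $\xi_v$ are analytic, so $f$ vanishes along those that start in $Y$. By step (1), the local flow $\Phi^v_t$ of $\xi_v$ preserves $Y$, in both time directions.

Fix $a\in Y$ and a basis $v_1,\dots,v_k$ of the range of $P(a)$, and put $L=a+\ker P(a)$. Since $\xi_{v_i}(a)=v_i$, the map
\begin{equation*}
\Psi(t,b)=\Phi^{v_1}_{t_1}\cdots\Phi^{v_k}_{t_k}(b)
\end{equation*}
is an analytic diffeomorphism from a neighborhood of $(0,a)$ in $\bR^k\times L$ onto a neighborhood of $a$ in $\bR^N$. Moreover, $\Psi(t,b)\in Y$ if and only if $b\in Y\cap L$.

If $a$ were not isolated in the algebraic set $Y\cap L$, a stratum of that set of positive dimension would come arbitrarily close to $a$. Applying $\Psi$ would produce a $(k+1)$-dimensional submanifold of $Y$, contradicting $\dim Y=k$. So near $a$ the set $Y$ is the image of $t\mapsto\Psi(t,a)$, and $a\in Y^\circ$. Together with step (2), this proves the first sentence of the theorem.

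\step{(5): The map $\pi:Y_{j+1}\to Y_j$ is a fiber bundle.} By Lemma \ref{le.law}, for $\eps,\eta>0$ the number
\begin{equation*}
\nu_{j+1}\{b\ :\ |b-a|<\eps,\ |\pi(b)-\pi(a)|<\eta\eps\}
\end{equation*}
does not depend on $a\in Y_{j+1}$. Divide by $\eps^{\dim Y_{j+1}}$ and let $\eps\to0$. We find that the volume of
\begin{equation*}
\{v\in T_aY_{j+1}\ :\ |v|<1,\ |\mathrm d\pi_a(v)|<\eta\}
\end{equation*}
does not depend on $a$ either. As $\eta\to0$ this volume has exact order $\eta^{\operatorname{rank}\mathrm d\pi_a}$, so $\pi$ has constant rank. Since $\pi$ is onto, Sard's theorem shows that it is a submersion. It is proper, so it is a fiber bundle by Ehresmann's theorem.
\end{proof}

\begin{remark}
Equality of the measures of balls of equal radius, which is all that steps (1) and (2) use, is compatible with singularities, at least for unbounded supports: the light cone in $\bR^4$ is an example \cite{kop}. The full coherent algebra enters in step (3).
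\end{remark}

\begin{corollary}\label{cor.mz}
If $\coh(X)$ is homogeneous and $X$ is locally connected and of finite covering dimension, then $X$ is homeomorphic to the manifold $Y_j$ for all large $j$.
\end{corollary}
\begin{proof}
Bundles over a disk are trivial, so a closed disk in $Y_j$ lifts successively to $Y_{j+1},Y_{j+2},\dots$ and hence embeds in $X$. Thus $\dim Y_j\le\dim X$, and the dimensions stabilize at some index $j_0$. From then on the bundle maps are finite coverings.

The preimage in $X$ of an open disk $U\subseteq Y_{j_0}$ is therefore homeomorphic, over $U$, to $U\times C$ with $C$ compact and totally disconnected. Local connectedness makes $C$ finite. So $e_{j_0}$ is locally injective, and Lemma \ref{le.eig} applies.
\end{proof}

\section{Distance-regular metric measure spaces}\label{se.dr}

We can now prove Theorem \ref{th.main-init}, together with its converse.

\begin{theorem}\label{th.main}
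Let $(X,d,\mu)$ be a connected metric measure space with more than one point. It is distance-regular if and only if $X$ carries the structure of a compact rank-one symmetric space for which $\mu$ is the normalized volume and $d$ is a strictly increasing function of the Riemannian distance.
\end{theorem}
\begin{proof}
Sufficiency is clear, since the isometry group of such a space preserves $\mu$ and is transitive on the pairs at each distance. Assume then that $X$ is distance-regular. By connectedness the range of $d$ is an interval $[0,D]$, with $D>0$. The kernels \eqref{eq:chord} belong to $\coh(X)$, so they are radial.

\step{(1): $X$ is a manifold.} Choose $j$ such that $e_j$ is not constant, and define
\begin{equation*}
\delta(x,y)=\min\{d(x,z)\ :\ e_j(z)=e_j(y)\}.
\end{equation*}
Whether $e_j(z)=e_j(y)$ is decided by $d(z,y)$. So \eqref{eq:chain}, for chains of two steps, shows that $\delta$ is radial, and in particular symmetric. It is $1$-Lipschitz in $x$, hence also in $y$. Therefore $\delta=\theta\circ d$ for a continuous map $\theta:[0,D]\to[0,D]$.

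If $z$ attains the minimum, then $\delta(x,z)=\delta(x,y)=d(x,z)$. This says that $\theta\circ\theta=\theta$, so $\theta$ is the identity on its range. That range is an interval $[0,D']$, and $D'>0$ because $e_j$ is not constant. Hence $0<d(x,y)\le D'$ implies $\delta(x,y)>0$, that is, $e_j(x)\ne e_j(y)$.

Thus $e_j$ is locally injective. By Lemma \ref{le.eig} we may increase $j$ so that $e=e_j$ is injective. Theorem \ref{th.smooth} now identifies $X$ with a closed connected real-analytic submanifold of Euclidean space, of some dimension $n\ge1$, and $\mu$ with its normalized volume. We give $X$ the induced Riemannian metric, with distance $r$.

\step{(2): $d$ is a strictly increasing function of $r$.} Let $r_\eps(x,y)$ be the infimum of
\begin{equation*}
\sum_i|e(z_i)-e(z_{i-1})|
\end{equation*}
over the chains from $x$ to $y$ in which every summand is at most $\eps$. By \eqref{eq:chain}, $r_\eps$ is radial. On a compact submanifold, the ratio of chord length to Riemannian distance tends to $1$ uniformly as the chord length tends to $0$. So $r_\eps\to r$ as $\eps\to0$, and $r=\rho\circ d$ for some function $\rho$.

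Choose $x,y$ with $d(x,y)=D$ and a minimizing unit-speed geodesic $\gamma:[0,\ell]\to X$ from $x$ to $y$. The continuous function $\tau(t)=d(x,\gamma(t))$ maps $[0,\ell]$ onto $[0,D]$ and satisfies $\rho(\tau(t))=t$. It is therefore an increasing homeomorphism with inverse $\rho$, and $d=\tau\circ r$.

\step{(3): $X$ is harmonic.} By step (2) and Lemma \ref{le.dr}, the law of $z\mapsto(r(x,z),r(y,z))$ depends only on $r(x,y)$. Consequently, the mean of $r(x,\cdot)$ over the geodesic ball of radius $\eps$ about $y$ depends only on $\eps$ and $r(x,y)$. When $r(x,y)$ is positive and less than the injectivity radius, this mean equals
\begin{equation*}
r(x,y)+\frac{\eps^2}{2(n+2)}\,\Delta_y\,r(x,y)+o(\eps^2).
\end{equation*}
So in that range $\Delta_y\,r(x,y)$ is a function of $r(x,y)$, as required.

\step{(4): Conclusion.} If $n=1$, then $X$ is a circle. If $n\ge2$ and $X$ is simply connected, Theorem \ref{th.sza} applies. In the remaining case we show that $X$ is a real projective space, by the familiar closed-geodesic argument for harmonic manifolds (cf. \cite[Chapter 6]{besse}).

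For a unit-speed geodesic $\gamma:\bR\to X$, the function
\begin{equation}\label{eq:helix}
t\mapsto|e(\gamma(t))-e(\gamma(0))|^2
\end{equation}
is real-analytic. For small $t\ge0$ it does not depend on $\gamma$, because \eqref{eq:chord} is a function of $r$. So it does not depend on $\gamma$ for any $t$.

Let $\widetilde X$ be the universal cover. Fix a lift $p$ of a point $x\in X$, let $q$ be a nearest other lift of $x$, and let $\ell_0$ be the distance from $p$ to $q$. Some geodesic issuing from $x$ returns to $x$ at time $\ell_0$. By \eqref{eq:helix} and the injectivity of $e$, they all do. Hence $\exp_p(\ell_0v)$ is a lift of $x$ for every unit vector $v$. The unit sphere is connected, so this lift is always $q$.

Every geodesic from $p$ thus minimizes up to time $\ell_0$, when it reaches $q$, and none minimizes beyond. It follows that $\widetilde X$ is compact, that the cut locus of $p$ is $\{q\}$, and that $p$ and $q$ are the only lifts of $x$. In particular $\widetilde X$ is homeomorphic to a sphere. By Theorem \ref{th.sza} it is a rank-one symmetric space, hence a round sphere. The nontrivial deck transformation is an isometric involution without fixed points, which must be the antipodal map.
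\end{proof}

Connectedness can be dropped at the price of finite combinatorics. Write $x\sim_\eps y$ if $x$ and $y$ are joined by a chain whose steps have length less than $\eps$. The classes of $\sim_\eps$ are open, hence finite in number. Two points lie in the same component of $X$ exactly when $x\sim_\eps y$ for all $\eps$.

If $X$ is distance-regular, then by \eqref{eq:chain} the indicator function $E_\eps$ of $\sim_\eps$ is a radial kernel. It has finite rank.

\begin{corollary}
A distance-regular metric measure space either has finitely many components, each of them as in Theorem \ref{th.main}, or is an inverse limit of finite symmetric association schemes.
\end{corollary}
\begin{proof}
Whether two points lie in the same component is decided by their distance. Suppose some component has diameter $D_0>0$. It realizes every distance in $[0,D_0]$, so any two points at distance at most $D_0$ share a component. The components are therefore open and finite in number, and by Lemma \ref{le.law} none is a single point. Each of them, with the normalized restriction of $\mu$, inherits condition (b) of Lemma \ref{le.dr}. So Theorem \ref{th.main} applies to it.

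Otherwise $X$ is totally disconnected, and it is the inverse limit of the finite sets $X_\eps=X/{\sim_\eps}$. By Lemma \ref{le.law} all classes of $\sim_\eps$ have the same measure. The members of $\coh(X)$ that descend to $X_\eps\times X_\eps$ thus form a coherent algebra of symmetric matrices, that is, the Bose--Mesner algebra of a symmetric association scheme. These algebras exhaust $\coh(X)$, since $|X_\eps|^2\,E_\eps*F*E_\eps\to F$ uniformly for every $F\in\coh(X)$.
\end{proof}

\begin{remark}
Theorem \ref{th.main} has no analogue for noncompact spaces: the nonsymmetric Damek--Ricci spaces \cite{dr} satisfy the condition on intersections of balls but are not two-point homogeneous. We also leave open whether a connected $X$ with homogeneous coherent algebra always has a transitive isometry group.
\end{remark}

\subsection{Delsarte spaces}

The next definition is Neumaier's \cite{neu}, extended as in \cite{lev} to allow a change of variable in the distance. Powers of kernels are pointwise.

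\begin{definition}\label{def.del}
A metric measure space is a {\it polynomial space} if there is a strictly monotone continuous function $s$ such that, for $h=s\circ d$ and all $i,j\ge0$, the kernel $h^i*h^j$ is a polynomial in $h$ of degree at most $\min(i,j)$. It is a {\it Delsarte space} if this holds for $h=d^2$.
\end{definition}

\begin{theorem}\label{th.del}
An infinite polynomial space is a compact rank-one symmetric space with its normalized volume, and $h$ is an affine function of $\cos(\pi r/\ell)$, where $\ell$ is the Riemannian diameter. The infinite Delsarte spaces are precisely these spaces with $d=\lambda\sin(\pi r/2\ell)$, $\lambda>0$.
\end{theorem}
\begin{proof}
Let $X$ be an infinite polynomial space, and let $R_n$ be the span of $1,h,\dots,h^n$. The union of the $R_n$ is uniformly dense in the radial kernels. These are therefore closed under convolution, so $X$ is distance-regular. By the same density,
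\begin{equation*}
F*R_n\subseteq R_n\qquad\text{for all }F\in\coh(X).
\end{equation*}
All members of $\coh(X)$ are symmetric, so convolution on $\coh(X)$ is commutative.

Since $X$ is compact and infinite, $d$ takes arbitrarily small positive values. Hence $\dim R_n=n+1$. Let $Q_n$ span the orthogonal complement of $R_{n-1}$ in $R_n$, for the inner product of $L^2(X\times X)$. Convolution by $F\in\coh(X)$ is self-adjoint for this inner product, so
\begin{equation}\label{eq:q}
F*Q_n=\lambda_n(F)\,Q_n
\end{equation}
for some scalars $\lambda_n(F)$.

\step{(1): Every $F\in\coh(X)$ of finite rank is a polynomial in $h$.} By Lemma \ref{le.mult}, the space $F*\coh(X)=\coh(X)*F$ is finite-dimensional. It contains every $Q_n$ with $\lambda_n(F)\ne0$, so there are only finitely many such $n$. For all other $n$,
\begin{equation*}
\langle F,Q_n\rangle=\int(F*Q_n)(x,x)\dd\mu(x)=0.
\end{equation*}
As $F$ lies in the closed span of the $Q_n$, it is a finite linear combination of them.

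\step{(2): $X$ is connected.} By step (1), $E_\eps=p(h)$ for a polynomial $p$. We have $p(s(t))=1$ for each of the infinitely many distances $t<\eps$. So $p$ is identically $1$, and $\sim_\eps$ has a single class for every $\eps$.

\step{(3): The metric.} By Theorem \ref{th.main}, $X$ is a compact rank-one symmetric space with its normalized volume, and $h$ is a strictly monotone function of $r$. The kernels $Z_j$ of \S\ref{subse.harm} are radial, so they lie in $\coh(X)$, and their span is dense there.

Choose $j$ with $Z_j*Q_1\ne0$. This kernel is a multiple of $Z_j$, and by \eqref{eq:q} it is also a multiple of $Q_1$. Thus $Z_j$ is a nonconstant affine function of $h$, and hence strictly monotone in $r$. It has $j$ distinct zeros as a function of $r$, so $j=1$. This proves the first assertion. When $h=d^2$, the vanishing of $h$ on the diagonal makes it a multiple of $1-\cos(\pi r/\ell)=2\sin^2(\pi r/2\ell)$.

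The converse is well known. For a multiple of the chordal metric, $d^{2i}$ is a linear combination of $Z_0,\dots,Z_i$. So $d^{2i}*d^{2j}$ is a linear combination of the $Z_m$ with $m\le\min(i,j)$.
\end{proof}

\begin{remark}
Our standing assumptions of compactness and full support cost nothing here. Let a bounded separable metric space with a Borel probability measure satisfy the Delsarte condition. The case $j=0$ shows that all balls of a given radius have the same measure, which is positive by separability. So the space is totally bounded and the measure has full support. By continuity its completion is a Delsarte space in the sense of Definition \ref{def.del}.
\end{remark}

\end{document}
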